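# Lie algebras of finite coclass in characteristic zero, and graded Lie algebras of maximal class of every type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinite-dimensional pro-nilpotent Lie algebra of finite coclass in characteristic zero is, modulo a finite-dimensional ideal, either metabelian or of finite codimension in the completed positive Witt algebra. No grading is assumed. The proof goes through characteristic $p$. There we show, for all $n$ and $p$, that a graded Lie algebra of maximal class of type $n$ either embeds in one of type 1 or has linearly recurrent structure constants. For odd $p$ and $n\le p$ we give the complete list.

## 1. Results

An infinite-dimensional residually nilpotent Lie algebra $L$ has *finite coclass* if $\dim L/L^2<\infty$ and $\dim L^i/L^{i+1}=1$ for large $i$. It has *maximal class* if $\dim L/L^i=i$ for all $i\ge2$.

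An *algebra of type $n\ge1$* over a field $F$ is a Lie algebra with basis $z,e_n,e_{n+1},\dots$ such that
$$[e_i,z]=e_{i+1},\qquad [e_i,e_j]=c(i,j)e_{i+j}.$$
For $n=1$ these are the uncovered algebras of type 1 of [CV1]. For $N\ge n$, let $L[N]$ be the subalgebra spanned by $z$ and the $e_i$ with $i\ge N$. The basic examples are:

- $\mathfrak a_n$, with $c=0$;
- $\mathfrak m_n$, with $c(i,n)=1$ and $c(i,j)=0$ for $i,j>n$;
- in characteristic zero and for $n\ge2$, the algebra $W_n=\langle E_1,E_n,E_{n+1},\dots\rangle$, with $[E_i,E_j]=(i-j)E_{i+j}$.

### Previous work

In characteristic zero, Vergne [V] classified type 1. Fialowski [F] and Shalev–Zelmanov [SZ] classified type 2. The paper [SZ] also proves the coclass conjectures for graded algebras generated in degree one. Millionshchikov [Mi] conjectured that $\mathfrak a_n,\mathfrak m_n,W_n$ are the only algebras of type $n$. Barron, Kerner and Tvalavadze [BKT] proved this for $n=3$, and [T] treats polynomial structure constants. Without a grading, Löfwall [L] showed that soluble algebras of maximal class are metabelian. He asked whether every insoluble one lies in the Witt algebra.

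In characteristic $p$, type 1 was classified in [CMN, CN, J], and type 2 by Caranti and Vaughan-Lee [CV1, CV2]. Classifications are also known for $p>4n$ (Ugolini and Mattarei, see [MU]) and for $n=p$ (Scarbolo, see [IMS]). Both assume a first constituent of length greater than $4p$.

### New results

**Theorem A.** *Let $L$ be an infinite-dimensional pro-nilpotent Lie algebra of finite coclass over a field of characteristic zero. Then $L$ has a finite-dimensional ideal $Z$ such that $L/Z$ is metabelian or is isomorphic to a subalgebra of finite codimension in $x^2F[[x]]\partial_x$.*

*If $L$ has maximal class, then $L$ is metabelian or*
$$L\cong F(x^2+\kappa x^3)\partial_x+x^{n+1}F[[x]]\partial_x,\qquad n\ge2,\quad \kappa\in\{0,1\}.$$

By completion this applies to all residually nilpotent algebras of finite coclass. It answers Löfwall's question, with the Witt algebra taken in its completed form.

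**Theorem B.** *In characteristic zero, every algebra of type $n\ge2$ is isomorphic to $\mathfrak a_n$, $\mathfrak m_n$ or $W_n$.*

Call an algebra of type $n$ *rational* if $k\mapsto c(k,n)$ eventually satisfies a linear recurrence with constant coefficients. Proposition 7 describes these algebras.

**Theorem C.** *Let $L$ have any type $n$, over any field of characteristic $p>0$. Then $L$ is rational, or $L=M[n]$ for some $M$ of type 1. In both cases there is an $M$ of type 1 with $L[N]=M[N]$ for large $N$.*

**Corollary.** *Let $L$ be a graded Lie algebra of finite coclass in characteristic $p$, generated in degree one. After extension to an uncountable field, $L^N\cong M^N$ for some $N$ and some $M$ of type 1.*

Indeed, choose $z\in L_1$ outside the centralizers of the one-dimensional components $L_i$. Then $Fz+L^n$ has type $n$ for large $n$. So the known list of algebras of type 1 accounts for every finite coclass, up to commensurability.

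Write $\Delta u(k)=u(k)-u(k+1)$. For $\pi:\mathbb Z\to F$, let $L(\pi)$ have structure constants $c(i,j)=\Delta^{j-n}\pi(i)-\Delta^{i-n}\pi(j)$. When $n=p$, a *translate* of $L$ is obtained by adding a constant to all $c(i,p)$ with $i>p$. This adds a multiple of the derivation $(\operatorname{ad}z)^p$ to $e_p$, so it gives a Lie algebra [CV2, IMS].

**Theorem D.** *Let $p$ be odd and $2\le n\le p$. Up to isomorphism, the algebras of type $n$ are the following, together with their translates when $n=p$:*

1. *$M[n]$, with $M$ of type 1;*
2. *$\mathfrak m_n$;*
3. *$L(\pi)$ with $\pi(k)=\binom{k-1-\sigma}{q-n}$, where $q>2n$ is a power of $p$ and $\sigma\in\{1,\dots,n-1\}$;*
4. *if $n<p<2n$, $L(\pi)$ with $\pi(k)=\binom{k-1-\sigma}{p-n}$, where $\sigma\in F$.*

Family 3 is the one found in [CV1, MU, IMS]. Family 4 generalizes the extra family in characteristic 3 of [CV1].

Call an algebra of type $n$ *virtually abelian* if $c(i,j)=0$ for all large $i,j$. For odd $p$ and arbitrary $n$, Proposition 10 determines all algebras that are not virtually abelian. For the virtually abelian algebras with $n>p$, and for the rational algebras with $p=2$, we give the equations of Proposition 7 but not a list.

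### Facts used about type 1

For an algebra of type 1 put $\alpha(k)=c(k,1)$, so that the $k$-th two-step centralizer is $F(e_1-\alpha(k)z)$.

- **(T0)** In characteristic zero, $\alpha(k)$ is constant for $k\ge2$ [V].
- **(T1)** For odd $p$, $\alpha(k)$ is constant for $2\le k<2p$ [CMN, Theorem 5.5].
- **(T2)** For odd $p$, either $\alpha(k)=\alpha(2)$ for all $k\ge2$ prime to $p$, or $\alpha$ is eventually periodic with a period of the form $p^l$ or $p^l-1$. This is the dichotomy "inflated or Albert–Frank–Shalev" of [CN, §4].

The proof of Theorem C uses none of these facts.

## 2. Preliminaries

Until Section 7, $L$ has type $n\ge2$. Operators act on the right.

### Rows and modules

The Jacobi identity with $z$ gives
$$c(i,j)=c(i+1,j)+c(i,j+1).\tag{1}$$
*Row $j$* is the sequence $k\mapsto c(k,j)$. Thus $\Delta$ takes row $j$ to row $j+1$.

Given a sequence $u$ on $\mathbb Z$, put $g(k,j)=\Delta^{j-n}u(k)$. Define operators
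$$v_kt=v_{k+1},\qquad v_kB_j=g(k,j)v_{k+j}\quad(j\ge n),$$
so that $B_{j+1}=[B_j,t]$. Call $u$ a *module* if $[B_i,B_j]=c(i,j)B_{i+j}$, that is,
$$g(k,i)g(k+i,j)-g(k,j)g(k+j,i)=c(i,j)g(k,i+j).\tag{2}$$
Row $n$ satisfies (2) for $k\ge n$. Fix a nonprincipal ultrafilter. If $k_l\to\infty$, then $u(k)=(c(k_l+k,n))_l$ is a module over the ultrapower of $F$. We call it a *limit module*.

**Lemma 1.** *If $L$ is not virtually abelian, the runs of zeros in any fixed row have bounded length.*

*Proof.* For row $N$, choose $i,j\ge N$ with $c(i,j)\ne0$. Suppose the row vanishes on $[k,k+i+j-N-1]$. Then $c(k,i)=c(k,j)=0$, and (2) makes its next entry vanish. So the row is eventually zero, and $L$ is virtually abelian. ∎

### The generating function

Let $a$ be an indeterminate and $b=1-a$. Put
$$\mathbb K=F((x^{-1})),\qquad O=F[x,x^{-1},(1-x)^{-1}].$$
The *transform* of a linear functional $\chi$ on $F[a]$ is
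$$\chi\Big(\frac1{x-a}\Big)=\sum_{k\ge1}\chi(a^{k-1})x^{-k}.$$
Polynomials act on functionals by $(f\chi)(h)=\chi(fh)$. This multiplies the transform by $f(x)$, modulo polynomials.

By (1) there is a functional $\phi$ on $F[a]$ with $c(i,j)=\phi(a^{i-1}b^{j-1})$ for $i,j\ge n$. Its transform $G$ is well defined modulo $O$, and antisymmetry gives
$$G(1-x)\equiv G(x)\pmod O.$$
The algebra $L$ is rational if and only if a nonzero polynomial kills $\phi$, or equivalently $G\in F(x)$. This property is unchanged on passing to $L[N]$. Virtually abelian algebras are rational.

### Inflation

Put
$$\eta(i,j)=i\,c(i,j+1)-j\,c(i+1,j)=i\,c(i,j)-(i+j)c(i+1,j).$$
In characteristic $p$, call $L$ *inflated* if $\eta=0$. The next two constructions are those of [CMN], written for arbitrary type.

The *deflation* $L^\downarrow$ has type $\lceil n/p\rceil$ and constants $c(pi,pj)$.

For $H$ of type $n'$, tensor the span of its $e_i$ with $F[y]/(y^p)$. Adjoin the derivation $1\otimes\partial_y-[\,\cdot\,,z]\otimes y^{p-1}$, and give $e_i\otimes y^s/s!$ degree $pi-s$. The result $H^\uparrow$ has type $p(n'-1)+1$, with
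$$c^\uparrow(pi-s,pj-s')=\binom{s+s'}s c(i,j)\qquad(0\le s,s'<p).$$
This formula shows that $H^\uparrow$ is inflated. It also shows that $H^\uparrow$ is rational, or virtually abelian, whenever $H$ is.

**Lemma 2.** *If $L$ is inflated, then $L=(L^\downarrow)^\uparrow[n]$.*

*Proof.* When $\eta=0$ and $p\nmid i$, the value $c(i,j)$ is determined by $c(i+1,j)$. The same holds in the second variable. So $c$ is determined by its values on multiples of $p$. ∎

For a scalar $r$, define $v_k\varepsilon_r=(k-1+r)v_{k-1}$. For any sequence $u$, the operator $B_n$ commutes with $\varepsilon_r$ exactly when
$$(k-1+r)u(k-1)=(k+n-1+r)u(k).\tag{3}$$

**Lemma 3.** *If (3) holds, then $\varepsilon=\varepsilon_r$ commutes with every $B_j$, and $B_{j+1}\varepsilon=jB_j$. The operators $J(i,j)=[B_i,B_j]-c(i,j)B_{i+j}$ satisfy*
$$J(i+1,j)\varepsilon=iJ(i,j)+\eta(i,j)B_{i+j}.\tag{4}$$
*In particular, if $u$ is a module then $\eta(i,j)B_{i+j}=0$.*

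*Proof.* Since $[t,\varepsilon]=1$, commutation follows by induction on $j$. Since $v_kt\varepsilon=(k+r)v_k$, we have $B_{j+1}\varepsilon=[B_j,t\varepsilon]=jB_j$. Substitution gives (4). ∎

**Lemma 4.** *Suppose that $L$ is not virtually abelian, and that $c$ has arbitrarily long runs of zeros on antidiagonals $i+j=\mathrm{const}$. Then $\eta=0$.*

*Proof.* By (1), a run on an antidiagonal gives an equally long run in some row. Fix the interval of such a run, and take the least $j$ for which row $j$ vanishes there. If the interval is long, then $j\ge n+2$ by Lemma 1.

On this interval, row $j-1$ is a constant $\gamma\neq0$ and row $j-2$ is $-\gamma(k-1+r)$ for some $r$. Rows $j,\dots,j+n-1$ vanish except near its end. Let $u$ be row $n$. Equation (2) for the pairs $(j-1,n)$ and $(j-2,n)$ gives
$$u(k+j-1)=u(k),\qquad (k-1+r)u(k+j-2)=(k+n-1+r)u(k).$$
Thus (3) holds on the interval, apart from at most $n+1$ points at its ends.

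Centring at such intervals gives a limit module satisfying (3). All its operators $B_j$ are nonzero by Lemma 1. Now apply Lemma 3. ∎

## 3. A functional equation

The next lemma linearizes (2). We shall apply it where two modules first differ, and where one module first has a pole.

**Lemma 5.** *Let $u$ be a sequence defined for $k<0$, so that $g(k,j)$ is defined for $k+j<n$. Let $w\ge0$. Let $\kappa$ be a sequence with $\kappa(k)=0$ for $k<w$ and $\kappa(w)=1$, and put $K(k,j)=\Delta^{j-n}\kappa(k)$. Suppose that*
$$g(k,i)K(k+i,j)-g(k,j)K(k+j,i)=c(i,j)K(k,i+j)\tag{5}$$
*whenever $k+i<n$ and $k+j<n$. Put*
$$R(X)=(1+X)^{1-n}\sum_{m\ge0}\kappa(w+m)(-X)^m .$$
*There is $\Psi_0\in\mathbb K$, depending only on $u$, such that $\Psi=x^{-w}\Psi_0$ satisfies*
$$R(X)\,G\Big(\frac{x}{1+X}\Big)\equiv R\Big(\frac X{x-X}\Big)\Psi(x-X)+R\Big(\frac X{1-x}\Big)\Psi(1-x)\pmod{O[[X]]}.\tag{6}$$
*The coefficient of $X^0$ in (6) requires (5) only for $k+i+j-n=w$.*

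*Proof.* Let $P_m(j)$ be the coefficient of $X^m$ in $(1+X)^{j-1}R(X)$. The binomial theorem gives
$$K(w+m+n-j,j)=(-1)^{m+j-n}P_m(j).$$
Put $d(l,j)=-(-1)^jg(n-j-l,j)$ for $l\ge1$. Taking $k=w+m+n-i-j$ in (5) gives, for $i,j>w+m$,
$$c(i,j)P_m(i+j)=d(i-m-w,j)P_m(i)-d(j-m-w,i)P_m(j).\tag{7}$$

The array $d$ satisfies (1). So $d(l,j)=\psi_0(a^{l-1}b^{j-1})$ for some functional $\psi_0$ on $F[a,a^{-1}]$. Let $\Psi_0$ be its transform, and put $\psi=a^{-w}\psi_0$.

Fix $N$ and work over $\Lambda=F[X]/(X^N)$. Multiply (7) by $X^m$ and sum over $m<N$. For large $i,j$ and $H(\xi)=\xi^{i-1}(1+X-\xi)^{j-1}$, the result is
$$(1+X)R(X)\,\phi\big(H((1+X)a)\big)=\psi\big(R(X/a)H(a+X)\big)-\psi\big(R(X/a)H(b)\big).$$
Regard the difference of the two sides as a functional of $H\in\Lambda[\xi]$. It is killed by a power of $\xi(1+X-\xi)$. Since $x(1+X-x)$ is a unit in $O\otimes\Lambda$, its transform lies in $O\otimes\Lambda$. This is (6) modulo $X^N$. ∎

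## 4. Non-rational algebras in characteristic $p$

**Proposition 6.** *In characteristic $p>0$, every non-rational algebra of type $n\ge2$ is inflated.*

*Proof.* By Lemma 4 it suffices to find long runs of zeros on antidiagonals. We may look for them in a subalgebra $L[N]$, so we assume that $n$ is a power of $p$. Throughout, $Q>n$ denotes a power of $p$.

**Step 1: two limit modules that agree on a half-line.** Let $u$ be row $n$, and put $\omega(k)=c(k,Q)+c(Q,n)$. Identify elements of $L$ with their adjoint operators, so that $[e_j,z^Q]=e_{j+Q}$ and $[e_j,z^n]=e_{j+n}$. Direct expansion shows that, for an indeterminate $\lambda$,
$$\big[z^n+\lambda e_n,\ z^Q+\lambda(e_Q+c(Q,n)z^Q)\big]=0.$$
Applying this to $e_k$ gives
$$(1+\lambda u(k))(1+\lambda\omega(k+n))=(1+\lambda\omega(k))(1+\lambda u(k+Q)).$$
So the multisets $\{u(k),\omega(k+n)\}$ and $\{\omega(k),u(k+Q)\}$ coincide. In the free abelian group on the set $F$, the element
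$$[u(k)]+[u(k+n)]+\dots+[u(k+Q-n)]-[\omega(k)]$$
therefore depends only on $k$ modulo $n$. Hence there is a finite set $S_Q$ containing all but at most $n$ of any $Q$ consecutive entries of $u$.

Given $N$, take $Q$ large. Then infinitely many blocks of $N$ consecutive entries lie in $S_Q$, so two such blocks coincide. If $N$ consecutive entries always determined the next one, $u$ would be eventually periodic. So for every $N$ there are two equal blocks of length $N$ followed by different entries.

In the limit we obtain two modules that agree for $k<0$ and differ at $0$. Their normalized difference $\kappa$ satisfies (5) with $w=0$. Extending $F$, we have (6) and (7).

**Step 2: the series $R$.** We claim that there is a constant $\delta$ with the following property. For infinitely many $Q$ there is an integer $j_0$ such that
$$(1+X)^{j_0}R(X)\equiv A(X)\pmod{X^Q}\tag{8}$$
for some polynomial $A$ of degree at most $\delta$.

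The field $\mathbb K$ has basis $1,x,\dots,x^{Q-1}$ over $F((x^{-Q}))$, and some coordinate of $G$ is not rational. Choose an $F(x^Q)$-linear map $F((x^{-Q}))\to F(x^Q)$ that kills $1$ but not this coordinate. Extend it $F(x)$-linearly to $\mathbb K$. It kills $O$ and commutes with the Hasse derivatives of order less than $Q$. Applying it to (6) gives rational functions $f\ne0$, $f_1$, $f_2$ with $f=f_1+f_2$ and
$$R(X)f\Big(\frac x{1+X}\Big)\equiv R\Big(\frac X{x-X}\Big)f_1(x-X)+R\Big(\frac X{1-x}\Big)f_2(x)\pmod{X^Q}.\tag{9}$$

Expand at $x=0$. Let $\mu=\operatorname{ord}f$, $\nu=\operatorname{ord}f_1$ and $\delta_Q=\max(\nu-\mu,0)$, allowing the value $\infty$.

Suppose $\nu$ is finite. The first and third terms of (9) have order at least $\nu-\delta_Q$ in $x$. The part of the middle term of lowest total degree in $x,X$ is a nonzero multiple of
$$x^\nu(1-Y)^\nu R\big(Y/(1-Y)\big),\qquad Y=X/x.$$
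Its coefficient of $Y^m$ must vanish for $\delta_Q<m<Q$. Substituting $Y=X/(1+X)$ gives (8) with $j_0=\delta_Q-\nu$ and $\deg A\le\delta_Q$. This proves the claim unless $\delta_Q\to\infty$.

Suppose then that $\delta_Q\to\infty$. Write $f$ as a scalar multiple of $x^\mu T(x)$, with $T(0)=1$. In total degrees less than $\min(\delta_Q,Q)$, equation (9) gives
$$(1+X)^{-\mu}R(X)\,T\Big(\frac x{1+X}\Big)=R\Big(\frac X{1-x}\Big)T(x).$$
Setting $x=0$ shows that $(1+X)^{-\mu}=1$ to this precision. Passing to an ultrapower, we obtain a power series $T$ with $T(0)=1$ and
$$R(X)\,T\Big(\frac x{1+X}\Big)=R\Big(\frac X{1-x}\Big)T(x).\tag{10}$$

Write $R=\sum R_mX^m$. The coefficients of $x$ and of $X$ in (10) give
$$(1+X)R'=R_1R,\qquad(1-x)T'=-R_1T.$$
The first equation implies $R_1(R_1-1)\cdots(R_1-p+1)=p!\,R_p=0$. So $R_1$ is represented by an integer $\rho$. Then $R/(1+X)^\rho$ and $T/(1-x)^\rho$ are series in $X^p$ and $x^p$, and they satisfy (10) in those variables. Iterating gives (8) with $A=1$ for every $Q$. The claim is proved.

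**Step 3: zeros.** By (8), $P_{Q-1}(j)$ is a nonzero $Q$-periodic function of $j$, supported on at most $\delta+1$ consecutive residues. Choose a large $S$ with $P_{Q-1}(S)\ne0$. By (7), $c(i,S-i)=0$ whenever $i$ and $S-i$ are at least $Q$ and avoid those residues. This gives a run of at least $Q/2-\delta-1$ zeros. ∎

## 5. Rational algebras

A *recurrent algebra* is a Lie algebra $\widehat M$ with basis $v_i$ ($i\in\mathbb Z$) and
$$[v_i,v_j]=c_1(i,j)v_{i+j},\qquad c_1(i,j)=\phi_1(a^{i-1}b^{j-1}),$$
where $\phi_1$ is a functional on $F[a]/(f)$ for some $f$ coprime to $ab$. We allow $\phi_1=0$. The shift $t$ is a derivation of $\widehat M$, and $t,v_1,v_2,\dots$ span an algebra $M$ of type 1.

Let $\pi:\mathbb Z\to F$ be killed by a power of $\Delta$. In this section put
$$h(k,j)=\Delta^{j-n}\pi(k),\qquad v_kB_j=h(k,j)v_{k+j}.$$

**Proposition 7.** *In any characteristic, the rational algebras of type $n\geq1$ are exactly those with constants*
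$$c(i,j)=c_1(i,j)+h(i,j)-h(j,i),$$
*where $B_n$ is a derivation of $\widehat M$ and*
$$[B_i,B_j]=c(i,j)B_{i+j}\qquad(i,j\ge n).\tag{11}$$
*In particular, $L[N]=M[N]$ for large $N$.*

*Proof.* Given such data, the elements $z=t$ and $e_j=v_j+B_j$ span the required algebra inside $\widehat M\rtimes\operatorname{Der}\widehat M$.

Conversely, let $L$ be rational. Decompose $\phi=\phi_1+\phi_a+\phi_b$, where the summands are killed respectively by a polynomial coprime to $ab$, a power of $a$, and a power of $b$. Put $h(k,j)=\phi_b(a^{k-1}b^{j-1})$ for $k\in\mathbb Z$. Antisymmetry gives the stated formula for $c$.

In each variable ranging over $\mathbb Z$, the expressions in the identities below satisfy linear recurrences with nonzero roots. So it suffices to check those identities for large arguments.

For large arguments $c_1=c$. Hence $c_1$ defines a Lie algebra $\widehat M$. In large degrees, $e_j$ acts as $\operatorname{ad}v_j+B_j$. Hence $B_j$ is a derivation of $\widehat M$. Expanding the commutator of two of these operators gives (11). ∎

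**Proof of Theorem C.** Use induction on $n$, the case $n=1$ being trivial. If $L$ is not rational, then $L=(L^\downarrow)^\uparrow[n]$ by Proposition 6 and Lemma 2. The algebra $L^\downarrow$ is non-rational and has smaller type. So $L^\downarrow=M[\lceil n/p\rceil]$ for some $M$ of type 1, and $L=M^\uparrow[n]$. The last assertion follows from Proposition 7. ∎

Return to $n\ge2$. Let $m$ be the largest integer with $\Delta^m\pi\ne0$, with $m=-1$ if $\pi=0$. Put $s=n+m$ and
$$\Omega(i,j)=h(i,j+1)+h(j,i+1).$$

**Lemma 8.** *Suppose $m\ge1$. Then $F$ has characteristic $p>0$, and the least power $q$ of $p$ exceeding $m$ divides $s$. The $B_j$ commute with some $\varepsilon_r$. Moreover:*

- *$\eta(i,j)=0$ for $i+j\le s$;*
- *$\eta=\eta_1-r\Omega$, where $\eta_1$ is formed from $c_1$.*

*Proof.* The operators $B_s$ and $B_{s-1}$ are nonzero multiples of $t^s$ and $\varepsilon_rt^s$, for some $r$. By (11) both commute with $B_n$, because $B_j=0$ for $j>s$. Thus $\pi$ has period $s$, and $B_n$ commutes with $\varepsilon_r$.

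In characteristic zero a nonconstant polynomial has no period. In characteristic $p$ the least period of $\pi$ is $q$, since $\Delta^Qu(k)=u(k)-u(k+Q)$ for powers $Q$ of $p$.

Lemma 3 gives the vanishing of $\eta$, and also
$$(i+r)h(i,j+1)=j\,h(i+1,j).\tag{12}$$
Substituting (12) into the definition of $\eta$ gives the last formula. ∎

**Corollary 9.** *In odd characteristic $p$, every algebra of type $n\ge2$ has $c(i,j)=0$ for $i,j>n$ with $i+j\le p$.*

*Proof.* If $L$ is rational with $m\le0$, then $L[n+1]=M[n+1]$ and (T1) applies. Otherwise $\eta(i,j)=0$ for $i+j\le p$, by Proposition 6 or Lemma 8. Start from $c(j,j)=0$ and use $(i+j)c(i+1,j)=i\,c(i,j)$. ∎

Define $v_k\Theta=kv_k$. Recall that the *centroid* of a Lie algebra consists of the operators commuting with all adjoint operators.

**Proposition 10.** *Let $p$ be odd. Suppose $L$ has type $n\ge2$ and is neither inflated nor virtually abelian. Then $L$ is rational, and one of the following holds:*

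1. *$B_n=\lambda t^n$, and this is a derivation of $\widehat M$;*
2. *$B_n=\lambda\Theta t^n$, where $t^n$ lies in the centroid of $\widehat M$ and $p\mid n+1$.*

*Conversely, all such data define algebras of type $n$. Every algebra that is not virtually abelian is obtained from one of these, or from one of type 1, by finitely many operations $H\mapsto H^\uparrow[N]$.*

*Proof.* By Proposition 6, $L$ is rational, and $\phi_1\neq0$. If $m\le0$ we have case 1. Let $m\ge1$. Then $p\mid s$, and both $t^s$ and $\varepsilon_rt^s$ are derivations.

The sequence $\alpha(k)=c_1(k,1)$ is nonzero, and its characteristic roots differ from $0$ and $1$. So it cannot have period $p^l$. By (T2), two possibilities remain.

*First suppose that $k\alpha(k)=k\alpha(2)$ for $k\ge2$.* Comparing characteristic roots shows that both sides vanish. Thus $\phi_1$ kills derivatives, so $\eta_1=0$. Equivalently, $\varepsilon_0$ lies in the centroid of $\widehat M$. It follows that $rt^{s-1}=(\varepsilon_r-\varepsilon_0)t^s$ is a derivation.

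If $r\ne0$, then $t^{s-2}=-[t^{s-1},\varepsilon_0]$ lies in the centroid, so $t^2$ is a derivation. This forces $2[v_it,v_jt]=0$ for all $i,j$, which is false. If $r=0$, then $L$ is inflated by Lemma 8. So this possibility does not occur.

*Hence $c_1$ has, in each variable, a period prime to $p$.* That $\varepsilon_rt^s$ is a derivation means
$$(i+j-1+r)c_1(i,j)=(i-1+r)c_1(i+s-1,j)+(j-1+r)c_1(i,j+s-1).$$
We can vary $i$ and $j$ modulo $p$ without changing the values of $c_1$. Therefore $s-1$ is a period of $c_1$, and $r=1$. So $t^{s-1}$ lies in the centroid.

If $m\ge2$, then $B_{s-2}$ is a nonzero multiple of $\varepsilon_1^2t^s$. Hence $v_k\mapsto k(k-1)v_{k-1}$ is a derivation. Choosing $i\equiv j\equiv1\pmod p$ with $c_1(i,j)\ne0$ gives $2=0$. Thus $m=1$, which is case 2.

For the converse, (11) is immediate in both cases. The last statement follows from Lemma 2. ∎

**Proof of Theorem D.** *Existence.* In families 3 and 4, taking $q=p$ in the latter,
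$$h(k,j)=(-1)^{j-n}\binom{k-1-\sigma}{q-j}.$$
These functions have period $q$ in $k$. The $B_j$ commute, by the identity $\binom y\mu\binom{y-\mu}\nu=\binom y\nu\binom{y-\nu}\mu$. If $i+j>q$, then $B_{i+j}=0$. The case $i+j\le q$ occurs only in family 3. There $0\le i-1-\sigma<q-j$, so $h(i,j)=0$, and likewise $h(j,i)=0$. Thus (11) holds.

*Completeness.* If $L$ is inflated, it is in family 1, because $L^\downarrow$ has type 1. Assume that $L$ is not inflated. Then it is rational.

Suppose $\phi_1\ne0$, and apply Proposition 10. If $\lambda=0$ or $n=p$, we get $M[n]$ or a translate. Otherwise $n<p$, and $\phi_1$ is killed by $1-a^n-b^n$ or by $1-a^n$. Then $\Delta\alpha$ satisfies a recurrence of order at most $p-1$. By (T1) it has $2p-3$ consecutive zeros. This forces $\phi_1=0$, a contradiction.

So $L=L(\pi)$. If $m\le0$, it is $\mathfrak a_n$ (in family 1) or $\mathfrak m_n$. Let $m\ge1$. Lemma 8 gives $s=q$ and $r\ne0$. If $q<2n$, then $q=p$, and $B_n$ is a multiple of $\varepsilon_r^{p-n}t^p$ by Lemma 3. This is family 4.

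Now let $q>2n$. By Lemma 8,
$$\Omega(i,j)=0\qquad(i,j\ge n,\ i+j\le q).\tag{13}$$
Put $\omega(i,j)=h(i,j+1)$. Equation (12) reads
$$(i+r)\omega(i,j+1)=(j+1)\omega(i+1,j).$$
For $i+j<q$, interchanging $i,j$ and using (13) gives
$$(j+r)\omega(i+1,j)=(i+1)\omega(i,j+1).$$
Adding the two equations gives $(r-1)\omega(i,j)=0$.

*Case $r\ne1$.* Then $\pi$ is constant on $[n,q-n]$. If $n<p$, the constant is zero by (3). If $n=p$, make it zero by translation. So $\pi$ is supported on $(-n,n)$ modulo $q$.

Let $\tau$ and $\sigma$ be the first and last points of its support in this interval. Equation (3) gives $r=-\sigma$ and $\sigma-\tau\equiv n-1\pmod p$. Since $0\le\sigma-\tau\le2n-2$, we get $\sigma-\tau=n-1$, and hence $0<\sigma<n$. Equation (3) now determines $\pi$ up to a scalar. This is family 3.

*Case $r=1$.* For $j=n-1,\dots,1$ define $B_j=j^{-1}B_{j+1}\varepsilon_1$. Then $[B_j,t]=B_{j+1}$. So $h$, and with it $c$ and $\Omega$, extends to all indices $\ge1$, preserving (1) and (12). The array $\Omega$ is symmetric, satisfies (1), and obeys
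$$(i+1)\Omega(i,j+1)=(j+1)\Omega(i+1,j).\tag{14}$$

We lower the bound $n$ in (13) one step at a time. Suppose (13) holds with lower bound $N$, where $2\le N\le n$. By (1), $\Omega(N-1,j)$ is constant for $N\le j\le q-N+1$. If $N<p$, this constant is zero by (14). If $N=n=p$, an initial translation makes it zero. Finally, $\Omega(N-1,N-1)=2\Omega(N-1,N)=0$.

Thus $\eta(i,j)B_{i+j}=0$ for all $i,j\ge1$. By (4), equation (11) descends from $i,j\ge n$ to $i,j\ge1$. By Proposition 7, $L$ or a translate of it lies in family 1. ∎

## 6. Characteristic zero: proof of Theorem B

If $L$ is rational, then (T0) gives $\phi_1=0$ and Lemma 8 gives $m\le0$. So $L$ is $\mathfrak a_n$ or $\mathfrak m_n$. Assume from now on that $L$ is not rational. We may take $F$ countable.

**Step 1: equation (6) holds over an extension field.** Write $F$ as an increasing union of finitely generated rings $A_l$ containing $1/l!$. Choose a valuation ring $V_l\supseteq A_l$ of $F$ lying over a maximal ideal of $A_l$. Its residue characteristic is a prime greater than $l$. Each nonzero element of $F$ is a unit in $V_l$ for large $l$.

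Some $c(i,j)$ with $i,j>n$ is nonzero. By Corollary 9, for large $l$ row $n$ cannot lie entirely in $V_l$, since otherwise we could reduce $L$ to the residue field. Let $k_l$ be the first position outside $V_l$. Then $k_l\to\infty$.

The corresponding limit module $u$ takes values in a valued field whose valuation is trivial on $F$. It satisfies $|u(k)|\le1$ for $k<0$, and $|u(0)|>1$.

Call $w\ge0$ a *record* if $|u(w)|>|u(k)|$ for all $k<w$. Divide (2) by $u(w)$ and pass to the residue field. This gives (5) for $k+i+j-n=w$. Here the half-line sequence is the residue of $u$, and $\kappa$ is the residue of $u/u(w)$. Lemma 5 yields
$$G(x)\equiv x^{-w}\Psi_0(x)+(1-x)^{-w}\Psi_0(1-x)\pmod O,$$
with $\Psi_0$ independent of $w$.

Three records $0<w<w'$ would give three such linear equations. Up to sign, their determinant is
$$(x^{-w}-1)\big((1-x)^{-w'}-1\big)-(x^{-w'}-1)\big((1-x)^{-w}-1\big).$$
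This is nonzero, because its two terms have different orders at $0$. So $G$ would be rational.

Hence there is a last record $w$. Then $u/u(w)$ is integral everywhere, so all of (5) holds, and therefore so does (6). Embed the countable field generated by the coefficients involved in $\mathbb C$.

**Step 2: $G$ has regular singularities.** Put $\theta=x\,d/dx$ and $A=\mathbb C[(1-x)^{-1}]$. The constant term of (6) gives $\Psi(1-x)\equiv G-\Psi$. The coefficient of $X^m$, multiplied by $x^m$, then gives
$$x^mq_m(\theta)G\equiv p_m(\theta)\Psi+R_m\frac{x^m}{(1-x)^m}(G-\Psi).$$
Here $p_m$ and $q_m$ are polynomials of degree $m$, both with leading coefficient $(-1)^m/m!$.

Let $\mathcal V=A\Psi+AxG+Ax\theta G+O$. The case $m=1$ gives
$$\theta\Psi-x\theta G\in A\Psi+AxG+O,$$
and hence $\theta^2\Psi-x\theta^2G\in\mathcal V$. The case $m=2$ gives $x^2\theta^2G-\theta^2\Psi\in\mathcal V+x\mathcal V$. Adding these and dividing by $x-1$ gives $x\theta^2G\in\mathcal V$. Thus $\theta\mathcal V\subseteq\mathcal V$.

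Adjoin to $(\Psi,xG,x\theta G)$ finitely many functions $x^\mu(1-x)^\nu$ to account for the terms in $O$. The resulting vector satisfies a system $\theta Y=\mathcal AY$ with entries in $A$. This system is singular only at $0,1,\infty$, and its singularities at $0$ and $\infty$ are of the first kind.

By the classical theory [CL, Chapter 4], $G$ converges near $\infty$ and continues to $\mathbb C\setminus[0,1]$. Near $0$ it is a finite sum of terms $x^\mu(\log x)^l$ times holomorphic functions. Since $G(1-x)\equiv G(x)$, the analogous statement holds near $1$.

**Step 3: asymptotics.** Apply singularity analysis [FS, Chapter VI] to $G(1/y)$. It shows that the coefficients of $G$, and hence all rows, have complete asymptotic expansions as $k\to\infty$. These expansions are finite sums
$$\sum k^\mu(\log k)^l f_{\mu,l}(1/k),\qquad \mu\in\mathbb C,\quad f_{\mu,l}\in\mathbb C[[1/k]].$$
Such expansions are unique, so they satisfy (2).

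No row has expansion zero. Otherwise, for some $j$, all derivatives of $(1-x)^jG(x)$ would be bounded as $x\to1^+$. By its local form, $G$ would then be meromorphic at $1$. By symmetry it would be meromorphic at $0$, and hence rational.

Order the monomials $k^\mu(\log k)^l$ lexicographically by $(\operatorname{Re}\mu,\operatorname{Im}\mu,l)$. The operator $\Delta$ lowers the real part of the leading exponent by at least one. So for all large $j$ the leading term of row $j$ has the form
$$\gamma_jk^{\nu-j}(\log k)^l,\qquad \gamma_{j+1}=(j-\nu)\gamma_j\ne0,$$
with $\nu$ and $l$ fixed. For large $i,j$, equation (2) becomes
$$(i-j)\nu\gamma_i\gamma_jk^{2\nu-i-j-1}(\log k)^{2l}+\cdots=c(i,j)\big(\gamma_{i+j}k^{\nu-i-j}(\log k)^l+\cdots\big).$$
If $\nu=0$, then $L$ is virtually abelian, which is excluded. So $\nu=1$ and $l=0$. Then $\gamma_j=\gamma(j-2)!$ for some $\gamma\neq0$, and
$$c(i,j)=\gamma\,(i-j)\frac{(i-2)!\,(j-2)!}{(i+j-2)!}.\tag{15}$$

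It remains to descend to all $j\ge n$. Suppose the rows beyond $j$ have the stated leading terms. Then row $j$ has expansion $C+\gamma(j-2)!\,k^{1-j}+\cdots$. If $C\ne0$, the left side of (2) for $i>j$ has leading monomial $k^{-i}$. The right side has leading monomial at most $k^{1-i-j}$. Since $j\ge2$, we get $C=0$.

Thus (15) holds for all $i,j\ge n$. Rescaling so that $\gamma=1$, and putting $E_1=z$ and $E_i=e_i/(i-2)!$, gives $W_n$. ∎

## 7. Removing the grading

Here $F$ has characteristic zero. Let $\mathfrak w=\langle E_i:i\ge n\rangle$, and let $\widehat{\mathfrak w}$ be its completion. The next two lemmas belong to the cohomology theory of vector fields developed by Feigin, Fuchs and Fialowski. We give direct proofs.

**Lemma 11.** *Let $s,w$ be positive integers. Every solution of*
$$(i-j)\lambda_{i+j}=(i+w-sj)\lambda_i-(j+w-si)\lambda_j\qquad(i,j\ge n)$$
*is a multiple of $\lambda_j=w-sj$.*

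*Proof.* Fix a large $i$. Compute $\lambda_{j+2i+1}$ from $\lambda_j$ by steps $i$ and $i+1$, in both orders. The two coefficients of $\lambda_j$ are different rational functions of $j$, since exactly one has a pole at $j=1$. So $\lambda_j$ is eventually a rational function of $j$.

This function satisfies the equation identically. It has no pole, because the right side has no pole along a line $i+j=\mathrm{const}$. If it is a nonzero polynomial of degree $m$, then
$$(i-j)(i+j)^m=(i-sj)i^m-(j-si)j^m,$$
which forces $m=1$. After subtracting a multiple of $w-sj$, the solution is therefore eventually zero. Taking $j$ large in the equation gives $\lambda_i=0$ for all $i$. ∎

The case $s=1$ says that every derivation of $\mathfrak w$ of degree $w\ge1$ is a multiple of $\operatorname{ad}E_w$.

**Lemma 12.** *A complete filtered Lie algebra with associated graded algebra $\mathfrak w$ is isomorphic, as a filtered algebra, to $\widehat{\mathfrak w}$.*

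*Proof.* It suffices to show that every 2-cocycle $(E_i,E_j)\mapsto\omega(i,j)E_{i+j+w}$ with $w\ge1$ is a coboundary. The higher terms of the bracket can then be removed one degree at a time.

To a sequence $P$ with an assigned degree $d$, associate the sequence of degree $d+j$
$$P*E_j=(k+d-j)P(k)-(k-j)P(k+j).$$
This is the action of $\mathfrak w$ on operators by commutation. Give $u_j(k)=\omega(k,j)$ degree $j+w$. The cocycle identity reads
$$u_i*E_j-u_j*E_i-(i-j)u_{i+j}=\omega(i,j)(k-i-j-w).\tag{16}$$

Germs of sequences at $+\infty$ form a module over the principal ideal domain $\mathcal D=F(k)[S^{\pm1}]$ of difference operators, where $S$ is the shift. So does $\mathcal E=F((1/k))[\log k]$.

The module $\mathcal E$ is divisible. Indeed, a nonzero operator expands as $\sum_{m\ge m_0}k^{-m}p_m(k\,d/dk)$ with polynomials $p_m$ and $p_{m_0}\ne0$. The operator $p_{m_0}(k\,d/dk)$ is surjective on each $k^\mu F[\log k]$. Preimages need a higher power of $\log k$ for only finitely many $\mu$. So one can solve term by term.

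By Baer's criterion $\mathcal E$ is injective. Hence there is a $\mathcal D$-linear map from germs to $\mathcal E$ that is the identity on $F(k)$. Applying it to (16), we may assume $u_j\in\mathcal E$.

For $P=k^s(\log k)^l$ of degree $d$, we have $P*E_j=(d-sj)P+{}$lower terms. Since $\mathfrak w$ is finitely generated, (16) shows that the monomials in all the $u_j$ have a common upper bound.

Suppose that some monomial exceeds $k$, and let $P=k^s(\log k)^l$ be the largest. Its coefficients $\lambda_j$ in the $u_j$ satisfy the equation of Lemma 11. Give $P$ degree $w$. Subtracting a fixed multiple of $P*E_j$ from each $u_j$ removes this monomial and preserves (16).

After finitely many steps, $u_j=\lambda_jk+{}$lower terms. The coefficient of $k$ in (16) now says that $\omega$ is the coboundary of $E_j\mapsto\lambda_jE_{j+w}$. ∎

**Proof of Theorem A.** First suppose there is $z\in L$ such that $t=[\,\cdot\,,z]$ maps $L^i/L^{i+1}$ onto $L^{i+1}/L^{i+2}$ for all large $i$. This is automatic if $F$ is uncountable.

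For a suitable $N\ge2$, the ideal $L^N$ then has a topological basis $f_j=f_0t^j$ ($j\geq0$). Put $I_j=L^{N+j}$, and write
$$[f_i,f_j]=\sum_{w\ge N}c_w(i,j)f_{i+j+w}.$$
Each $c_w$ satisfies (1). If $I_j$ is not abelian, let $w_j$ be the least $w$ occurring in its bracket. The constants $c_{w_j}$ on $I_j$ define an algebra of type $n_j=j+w_j$. By Theorem B, this *leading algebra* is $\mathfrak m_{n_j}$ or $W_{n_j}$.

*Case 1: some $I_j$ is abelian.* The algebra $L$ acts on $I_j\cong F[[t]]$ through a finite-dimensional nilpotent algebra. Suppose $t$ is not central in it. Then it contains an element $y$ with $[y,t]=g(t)$, where $0\ne g\in t^2F[[t]]$. But then $[y,f(t)]=g(t)f'(t)$ for all $f$, contradicting nilpotency.

So $L$ acts by power series in $t$, and $L^2$ centralizes $I_j$. Hence $Z=[L^2,L^2]$ is finite-dimensional.

*Case 2: some leading algebra is $W_n$.* By Lemma 12, $I_j\cong x^{n+1}F[[x]]\partial_x$. The algebra $L$ acts on $I_j$ by derivations that raise the filtration. By Lemma 11 these come from $x^2F[[x]]\partial_x$. The kernel $Z$ of the action meets $I_j$ trivially, so it is finite-dimensional. The image has finite codimension.

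*Case 3: every leading algebra is $\mathfrak m_{n_j}$.* We show that this is impossible. In this case $w_{j+1}>w_j$, so $n_{j+1}\ge n_j+2$. Also
$$[f_k,f_j]=\gamma_jf_{k+n_j}+\cdots\qquad(k>j),$$
with $\gamma_j\ne0$.

Since $w_j\to\infty$, equation (1) shows that each $k\mapsto c_w(k,j)$ is eventually polynomial. We obtain a representation of $I_0$ by formal sums of operators $(P,d):v_k\mapsto P(k)v_{k+d}$ with $P$ a polynomial. In it, $f_j=\gamma_jt^{n_j}+{}$terms of higher degree.

Fix $l$. We have
$$[(P,d),t^{n_l}]=\big(P(k)-P(k+n_l),\,d+n_l\big),$$
and every polynomial is such a difference. By successive conjugations with operators $1+(P,d)$, $d\geq1$, we may therefore assume that $f_l=\gamma_lt^{n_l}$ exactly.

Let $j>l$. The commutator $[f_j,f_l]$ has leading term $\gamma_l\gamma_{j+n_l}t^{n_{j+n_l}}$. So the first nonconstant coefficient of $f_j$ occurs in degree $d_j=n_{j+n_l}-n_l$. It is linear, with slope $-\gamma_{j+n_l}/n_l$.

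For $j>i>l$, the commutator $[f_j,f_i]$ is therefore a sum of two series with leading terms
$$\frac{n_i\gamma_i\gamma_{j+n_l}}{n_l}\,t^{d_j+n_i}\qquad\text{and}\qquad-\frac{n_j\gamma_j\gamma_{i+n_l}}{n_l}\,t^{d_i+n_j}.$$
But this commutator begins in degree
$$n_{j+n_i}\ge n_{j+n_l}+2(n_i-n_l)>d_j+n_i.$$
So the two leading terms cancel. Hence $\gamma_{j+n_l}=C_l\,n_j\gamma_j$ for all $j>l$, with $C_l\ne0$ independent of $j$.

Comparing $l=0$ and $l=1$ shows that $\gamma_{j+n_1-n_0}/\gamma_j$ is eventually constant. Then $C_0n_j=\gamma_{j+n_0}/\gamma_j$ is eventually periodic. This is impossible in characteristic zero, since $n_j$ is strictly increasing.

*Countable fields.* Apply the above to the completion of $L$ over an uncountable extension of $F$. In Cases 1 and 2, the centralizer of $L^i/L^{i+2}$ is the same hyperplane for all large $i$. So a suitable $z$ already exists over $F$.

*Maximal class.* Here the centre of $L$ is zero. A nonzero finite-dimensional ideal of a residually nilpotent algebra meets the centre, so $Z=0$.

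In Case 2, $z$ is a vector field vanishing to order exactly 2. A formal change of coordinate makes it a multiple of $(x^2+\kappa x^3)\partial_x$ with $\kappa\in\{0,1\}$. Let $n+1$ be the least order greater than 2 of an element of $L$. Repeated brackets with $z$ produce every higher order. Hence $L=Fz+x^{n+1}F[[x]]\partial_x$. ∎
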